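\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\para#1{\vskip .4\baselineskip\noindent{\bf #1}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\sE}{\mathscr E}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde O}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Averaging across Separatrices with FBm]{An Averaging Principle across Separatrices for Hamiltonian Systems Driven by Fractional Brownian Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a fast planar Hamiltonian flow with several wells, perturbed by a multiplicative one-dimensional fractional Brownian motion (fBm) with any Hurst index $H>\frac12$. We prove that the projection of the solution on the Reeb graph converges in law, jointly with the noise. Along the edges, the limit solves the averaged equation driven by the same fBm, so it keeps the memory of the noise. At a saddle, each excursion of the driving path into the side where the graph forks selects a branch. The selections are independent of one another and of the fBm, with probabilities proportional to the fluxes of the noise coefficient. This rule takes the place of the Freidlin--Wentzell gluing conditions. The initial point is deterministic, and no auxiliary white noise is added.
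\end{abstract}
\maketitle

\section{Introduction}\label{se-1}
A fractional Brownian motion (fBm) with Hurst index $H$ is a centred continuous Gaussian process $B$ with $B_0=0$ and $\E|B_t-B_s|^2=|t-s|^{2H}$; see \cite{MVN}. In this paper $B$ is one-dimensional, and $H\in(\frac12,1)$ and $T>0$ are fixed. In this range the correlations of the increments are not summable. On the other hand, the paths are regular enough for equations driven by $B$ to be solved path by path, using Riemann--Stieltjes integrals \cite{Z,NR}.

Let $\cH:\R^2\to\R$ and $\sigma:\R^2\to\R^2$ be smooth, and let $v=(\partial_2\cH,-\partial_1\cH)$. We consider, for $t\in[0,T]$ and up to a possible explosion, the fast-slow system
\begin{equation}\label{sys}
dX^\eps_t=\frac1\eps v(X^\eps_t)\,dt+\sigma(X^\eps_t)\,dB_t,\qquad X^\eps_0=x_0 .
\end{equation}
The fast variable is the position on an orbit of $v$, and the slow variable is the orbit itself. Our first assumption is the usual one for such systems.
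\begin{description}
\item[(H1)] $\cH(x)\to\infty$ as $|x|\to\infty$. There are finitely many critical points, all nondegenerate, and each connected component of a level set contains at most one of them.
\end{description}
Collapsing each component of a level set to a point gives the Reeb graph $\G$ and a projection $\Gamma:\R^2\to\G$. This graph is a tree. Local extrema give leaves, and saddles give vertices of degree three. The level component of a saddle is called a separatrix. A point $y$ inside an edge is a periodic orbit. Write $\cT(y)$ for its period, $I(y)$ for the area it encloses, and
\[
\Theta(y)=\int_{\text{region enclosed by }y}\dv\sigma\,dx
\]
for the outward flux of $\sigma$ through it. Let $\Theta_e(O)$ be the limit of $\Theta$ at a saddle $O$ along the edge $e$.
\begin{description}
\item[(H2)] $\dv\sigma$ is bounded, and $\Theta_e(O)\ne0$ for every saddle $O$ and every edge $e$ at $O$.
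\item[(H3)] $y_0=\Gamma(x_0)$ lies inside an edge, and $\Theta(y_0)\neq0$.
\end{description}

Averaging \eqref{sys} over the orbits gives, on each edge, the equation
\begin{equation}\label{ave}
dI=\Theta\,dB .
\end{equation}
Delete from $\G$ the leaves and the zeros of $\Theta$, and let $\G_0$ be the component of $y_0$ in what remains. Define the \emph{height} $S:\G_0\to\R$ as the continuous function with $S(y_0)=0$ and $dS=dI/\Theta$ on the edges. Then \eqref{ave} reads $dS=dB$. We give $\G_0$ the length element $|dS|$. Since $|d\Theta/dI|\le C$ and $|\Theta|\le CI$, every open end of $\G_0$ is at infinite distance.

Equation \eqref{ave} does not say what happens at a vertex $O$. By the divergence theorem, the three limiting fluxes directed away from the separatrix add up to zero. Hence one edge $e_0$, the \emph{trunk}, lies on one side of the height $S(O)$, and two edges $e_1,e_2$, the \emph{branches}, lie on the other side. Moreover
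\begin{equation}\label{prob}
p_i(O):=\frac{|\Theta_{e_i}(O)|}{|\Theta_{e_0}(O)|},\quad i=1,2,\qquad\text{satisfy}\qquad p_1(O)+p_2(O)=1 .
\end{equation}

\begin{defn}\label{def}
An \emph{excursion at $O$} is a maximal open interval $(a,a')\subset(0,T)$ on which $B$ is strictly on the branch side of $S(O)$, and such that $B_a=S(O)$. Given $B$, attach independent labels to all pairs consisting of a vertex $O$ and an excursion at $O$, the label $i$ having probability $p_i(O)$. The \emph{averaged process} is the continuous path $Y$ in $\G_0$ such that $Y_0=y_0$, $S(Y_t)=B_t$ for all $t$, and the following holds. If $(a,a')$ is an excursion at $O$ with label $i$ and $Y_a=O$, then $Y$ enters $e_i$ at time $a$.
\end{defn}

Lemma \ref{exist} shows that there is exactly one such path. Our main result is the following averaging principle.

\begin{thm}\label{thm1}
Suppose that {\rm(H1)--(H3)} hold. With probability tending to one as $\eps\to0$, the solution of \eqref{sys} exists and stays in $\Gamma^{-1}(\G_0)$ on $[0,T]$. Furthermore,
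\[
\sup_{t\le T}|S(\Gamma(X^\eps_t))-B_t|\to0\quad\text{in probability},
\]
and $(B,\Gamma(X^\eps))$ converges in law to $(B,Y)$ in $C([0,T];\R\times\G_0)$.
\end{thm}

\begin{rem}
Each $X^\eps$ is a function of $B$. If $\G_0$ has a vertex, then $Y$ is not. In that case $\Gamma(X^\eps)$ does not converge in probability, let alone in mean square, so the mode of convergence cannot be improved. The labels come from fluctuations of $B$ on time scales which vanish with $\eps$.
\end{rem}

\begin{rem}
The first marginal in Theorem \ref{thm1} does not depend on $\eps$. The theorem therefore survives an absolutely continuous change of the law of $B$; in particular, it holds for the driver $B_t-\gamma t$. An example is the oscillator with fluctuating damping,
\[
dq=\eps^{-1}p\,dt,\qquad dp=-\eps^{-1}U'(q)\,dt-\gamma p\,dt+p\,dB,
\]
in a double-well potential $U$. Here $\Theta=I$. Let the lobes of the separatrix have areas $I_1$ and $I_2$, and start outside them on an orbit of area $I_0$. The limit is on the outer orbit of area $I_0e^{B_t-\gamma t}$ whenever this number exceeds $I_1+I_2$. During each interval on which it is smaller, the limit stays in one well, which is well $i$ with probability $p_i=I_i/(I_1+I_2)$. Its orbit then has area $p_iI_0e^{B_t-\gamma t}$.
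\end{rem}

\begin{rem}
We do not treat several noises with non-proportional fluxes, or a general additional drift. In those cases there is no common height function, and we do not identify the limit.
\end{rem}

Stochastic averaging goes back to Khasminskii \cite{Kh}. For slow variables driven by fBm with $H>\frac12$, Pei, Inahama and Xu \cite{PIX} proved convergence in mean square when only the drift depends on the fast variable. Hairer and Li \cite{HL1} allowed the noise coefficient to depend on it too, and obtained convergence in probability. Diffusion limits and fluctuations are studied in \cite{HL2,LPSY,YX}. In these works the fast motion is a mixing random process. In \eqref{sys} it is deterministic and does not mix. Its period diverges at the separatrices, and its invariant measures bifurcate there.

Hamiltonian systems with several wells have a separate history. Freidlin and Wentzell \cite{FW} showed that white noise leads to a diffusion on $\G$ with gluing conditions at the vertices. Yan \cite{Yan} obtained such a limit for fast Markovian perturbations. For deterministic perturbations, the probabilities of capture into the wells are ratios of fluxes as in \eqref{prob}. They are made meaningful either by averaging over initial points, see Neishtadt \cite{N} and the history given there, or by adding a small white noise, as in Brin and Freidlin \cite{BF}. Closest to our setting, Gomez, Iyer, Le and Novikov \cite{GILN} treat a single-well oscillator with additive, algebraically decorrelating forcing. The flux of such a forcing is zero, and the limit is a diffusion without memory.

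These results leave open what happens at a separatrix when the memory survives averaging, and to our knowledge no limit theorem on a Reeb graph was known in that case. There are three obstacles. The limit has no generator on which to impose gluing conditions. A single passage of $B$ through a level involves infinitely many crossings. Finally, the independence of successive choices has to be extracted from a noise with long memory.

As in \cite{PIX}, we estimate the fBm pathwise, obtain cancellations from It\^o calculus for a Brownian motion, freeze the slow variable on short time scales, and stop when a norm of the driving path becomes large. Here the Brownian motion is the one in the moving average representation of $B$ itself. We borrow the Doss--Sussmann transformation \cite{D,Su}, correctors in the style of Kushner \cite{Ku}, the control of Jacobians from Anosov's theorem \cite{An}, and the area argument for capture probabilities \cite{N}. Definition \ref{def} is modelled on Walsh's labelling of Brownian excursions \cite{W}. The main new ingredient is Lemma \ref{rand}. It uses a finite cascade of time scales to show that the noise makes the fast variable uniform in total variation, even conditionally on the noise before and after the cascade. Its last stage conditions on all but two Gaussian directions, as in the stratification method \cite{DLS}.

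Section \ref{se-2} collects estimates for the noise and reduces \eqref{sys} to a random ordinary differential equation. Section \ref{se-3} constructs and characterises the averaged process. Theorem \ref{thm1} is proved in Section \ref{se-4}. Two deterministic estimates are deferred to the appendices.

\section{Preliminaries}\label{se-2}
Put $\eta=\eps^H$ and $\ell=\log(1/\eps)$. Because $H>\frac12$, the quantity $\eta^2/\eps$ is a positive power of $\eps$. The constants $c,C>0$ do not depend on $\eps$. We write $a\lesssim b$, or $a=\tO(b)$, if $|a|\le C\ell^Cb$. Functions on $\G$ are identified with their compositions with $\Gamma$.

Let $\phi_s$ be the flow of $v$, and let $\bar F$ be the time average of a function $F$ over a periodic orbit. We have $|\nabla I|=\cT|\nabla\cH|$. Hence any smooth vector field $V$ with outward flux $\Theta$ through the orbits satisfies
\begin{equation}\label{means}
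\overline{V\cdot\nabla I}=\Theta,\qquad\overline{\dv V}=d\Theta/dI .
\end{equation}

The process $\tilde B_t=\eps^{-H}B_{\eps t}$ is again an fBm. Extend it to $t\in\R$, and let $W$ be the two-sided Brownian motion in its moving average representation \cite{MVN}. Let $\mathscr F_t$ be generated by the increments of $W$ before time $t$. Define the stationary Gaussian process
\[
\xi_t=\int_{-\infty}^te^{-(t-r)}d\tilde B_r=\int_{-\infty}^tk(t-r)\,dW_r,\qquad k(u)=c_H\int_0^ue^{-(u-r)}r^{H-\frac32}dr .
\]
Its spectral density is a constant multiple of $|\nu|^{1-2H}/(1+\nu^2)$. Since $d\xi=d\tilde B-\xi\,dt$,
\begin{equation}\label{Z}
Z_t:=\eta\int_0^t\xi_r\,dr=B_{\eps t}-\eta(\xi_t-\xi_0).
\end{equation}
The kernel $k$ is bounded, and $|k'(u)|\le Cu^{H-3/2}$ for $u\le1$. Splitting its defining integral at $u/2$ gives $|k^{(j)}(u)|\le C_ju^{H-3/2-j}$ for $u\ge1$. Put $\alpha=(1+H)/2<1$ and
\[
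\|f\|_*=\sup_{0\le s\le2}|f(s)|+\max_{0\le j\le2}\ \sup_{s\ge1}s^{1+j-\alpha}|f^{(j)}(s)| .
\]
Then $\|k(u+\cdot)\|_*\le C(1+u)^{H-\alpha-1/2}$, which is square integrable in $u$. Set
\[
m_t(s)=\E[\xi_{t+s}\mid\mathscr F_t],\qquad N_t=\sup_{u>0}\frac{|W_t-W_{t-u}|}{(1+u)^{1-H/2}},\qquad\tau_*=\inf\{t\ge0:N_t\ge\ell\}.
\]

\begin{lem}\label{noise}
We have $|\xi_t|\le\|m_t\|_*\le CN_t$ for all $t$, and $\PP(\tau_*\le T/\eps)\to0$.
\end{lem}
\para{Proof:} Integration by parts gives
\[
m_t(s)=-\int_0^\infty k'(s+u)(W_t-W_{t-u})\,du .
\]
The bounds on $k$ yield the first assertion. By Fernique's theorem, $\sup_{0\le t\le1}N_t$ has a Gaussian tail. By stationarity, $\PP(\tau_*\le T/\eps)\le C\eps^{-1}e^{-c\ell^2}$. \qed

\medskip
Fix $u^0_1,u^0_2\in C_c^\infty(0,1)$ such that $\big(\int u^0_i(r)\,dr,\int(1-r)u^0_i(r)\,dr\big)$ is the $i$th unit vector of $\R^2$. For $\tau\ge1$, put $u_i(r)=\tau^{H-1}u_i^0(r/\tau)$.

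\begin{lem}\label{CM}
We can write $\xi=\xi^\perp+g_1u_1+g_2u_2$, where $g=(g_1,g_2)$ is a centred Gaussian vector independent of $\xi^\perp$. The covariance of $g$ and its inverse are bounded uniformly in $\tau\geq1$. In particular, given $\xi$ outside $(0,\tau)$, the Gaussian variable $\int_0^\tau\xi_r\,dr$ has variance at least $c\tau^{2H}$.
\end{lem}
\para{Proof:} By the formula for the spectral density and a change of variables, the Cameron--Martin inner product of $u_i$ and $u_j$ is
\[
C\int_\R\widehat{u^0_i}(\nu)\overline{\widehat{u^0_j}(\nu)}\,|\nu|^{2H-1}(1+\nu^2/\tau^2)\,d\nu .
\]
This Gram matrix is bounded and uniformly positive definite. Orthogonal projection on the span of $u_1,u_2$ gives the decomposition, and the covariance of $g$ is the inverse Gram matrix. Finally, $\xi=\xi^\perp$ outside $(0,\tau)$, and $\int_0^\tau\xi=\int_0^\tau\xi^\perp+\tau^Hg_1$. \qed

\medskip
We next localise. Choose $L$ so large that all vertices of $\G_0$ satisfy $|S|<L-1$. Let $D$ and $D'$ be the compact sets $\Gamma^{-1}\{|S|\le L\}$ and $\Gamma^{-1}\{|S|\le L+1\}$. Cut off $v$ and $\sigma$ outside a large ball containing $D'$, so that all solutions are global. Constants may depend on $L$. The cut-off will be removed in Lemma \ref{height}.

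Let $\Psi_a$ be the flow of $\sigma$, and define $z$ by $X^\eps_{\eps t}=\Psi_{\eta\xi_t}(z_t)$. The ordinary chain rule holds for paths of H\"older exponent greater than $\frac12$. It gives
\[
\dot z=(D\Psi_{\eta\xi}(z))^{-1}v(\Psi_{\eta\xi}(z))+\eta\xi\sigma(z),
\]
that is,
\begin{equation}\label{ode}
\dot z_t=v(z_t)+\eta\xi_tV(z_t)+\eta^2\xi_t^2V_2(z_t,\eta\xi_t),\qquad V=\sigma+Dv\,\sigma-D\sigma\,v ,
\end{equation}
with $V_2$ smooth. On $D'$ we have $\nabla\cH\cdot(V-\sigma)=-v\cdot\nabla(\nabla\cH\cdot\sigma)$, which has zero orbit average. So $V$ also has flux $\Theta$, and \eqref{means} applies to it. Before $\tau_*$, both $X^\eps_{\eps t}-z_t$ and $Z_t-B_{\eps t}$ are $\tO(\eta)$. It therefore suffices to study $z$ and $Z$ on $[0,T/\eps]$.

Since $\G_0$ is a tree, we can choose positive constants $w_e$ on its edges such that $w_{e_i}=p_i(O)w_{e_0}$ at every vertex. By \eqref{prob}, the function $\varrho=w_e/|\Theta|$ extends continuously to the vertices. Put
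\[
\mm(dx)=\varrho(x)\,dx .
\]
Over an edge $e$ we use coordinates $(S,\vartheta)$, where $\vartheta\in\R/\mathbb Z$ is the time from a fixed transversal divided by $\cT$. In these coordinates $\mm=w_e\,dS\,d\vartheta$.

Let $d(z)$ be the minimum of $1$ and the distance from $\Gamma(z)$ to the saddles, measured along $\G$ by $|d\cH|$. Put $\mathbf n=\nabla\cH/|\nabla\cH|^2$. The next lemma is proved in Appendix A.

\begin{lem}\label{orbits}
The following statements hold in $D'$.
\begin{itemize}
\item[(a)] $|\nabla\cH|^2\ge cd$, $\ c\le\cT\le C(1+|\log d|)$, and $\int_{D'}(d\vee\eta)^{-1}dx\lesssim1$.
\item[(b)] On each edge, $d\cT/dS\ne0$ near a saddle.
\item[(c)] Suppose $d=d(z)\ge\eta$. Then $|\nabla\cT(z)|\lesssim1/d$. If $|v\cdot\nabla F|\lesssim1$ and $|\mathbf n\cdot\nabla F|\lesssim1/d$ on the orbit of $z$, then $|\nabla(F\circ\phi_s)(z)|\lesssim(1+s)/d$ for all $s\ge0$.
\end{itemize}
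\end{lem}

\section{Existence and Uniqueness for the Averaged Process}\label{se-3}
Fix $\rho\in(0,1)$ smaller than half the length of every edge of $\G_0$. Take it so small that $d\cT/dS\ne0$ on the edges within distance $\rho$ of any vertex. A \emph{lift} of $B$ is a continuous path $Y$ in $\G_0$ with $Y_0=y_0$ and $S(Y)=B$.

\begin{lem}\label{exist}
For any choice of the labels, exactly one lift obeys the rule in Definition \ref{def}.
\end{lem}
\para{Proof:} Split $[0,T]$ into finitely many intervals on which $B$ oscillates by less than $\rho$. On each of them a lift meets at most one vertex $O$. Until it does so, it is determined by its height. From then on it must be at $O$ when $B=S(O)$, on the trunk when $B$ is on the trunk side, and on the labelled branch during each excursion. This prescription is continuous, because the distance to $O$ equals $|B-S(O)|$. \qed

\medskip
For a lift $Y$, a vertex $O$ and $0<t_0<t\le T$, let $A(O,t_0,t)$ be the following event: $Y_{t_0}$ is inside the trunk of $O$, $B_t$ is strictly on the branch side of $S(O)$, and $|B-S(O)|<\rho$ on $[t_0,t]$.

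\begin{lem}\label{char}
Let $Y$ be a random lift of $B$. Suppose that, for all $O$, $t_0$ and $t$,
\begin{equation}\label{onestep}
\PP\big(Y_t\in e_1\bigm|B,\ Y|_{[0,t_0]}\big)=p_1(O)\qquad\text{a.s. on }A(O,t_0,t).
\end{equation}
Then $(B,Y)$ has the law described in Definition \ref{def}.
\end{lem}
\para{Proof:} The maximum and the minimum of $B$ over a compact interval in $(0,T]$ have no atoms. Indeed, a smooth function which vanishes at $0$ and equals $1$ on that interval belongs to the Cameron--Martin space. So, almost surely, no $S(O)$ is the value of a local extremum of $B$ at a positive time.

Fix such a path $B$, for which moreover \eqref{onestep} holds under the conditional law for all rational $t_0,t$. Let $(a,a')$ be an excursion at $O$ with $a>0$. Choose a rational $t>a$ close to $a$. There are rationals $t_0\uparrow a$ at which $B$ is strictly on the trunk side. For those close to $a$, the event $A(O,t_0,t)$ coincides with $\{Y_a=O\}$. On this event, $Y_t$ lies on the branch entered at time $a$. By \eqref{onestep} and martingale convergence, this branch is $e_1$ with probability $p_1(O)$, given $Y|_{[0,a]}$.

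If $Y_a=O$, label the excursion by the branch entered. Otherwise give it an auxiliary independent label with law $(p_1(O),p_2(O))$. Take finitely many excursions and order them by their left endpoints. The branch entered at one endpoint is known before any later endpoint, and $Y$ is at one vertex at most at a given time. Successive conditioning therefore shows that the labels are independent, with the required laws. Lemma \ref{exist} finishes the proof. \qed

\section{Proof of Main Result}\label{se-4}
The proof has five steps. In Step 1 we estimate oscillatory integrals, keeping track of the distance to the separatrices. In Step 2 we deduce that the height follows the noise, and that $\mm$ is almost preserved, for most initial points. Step 3 shows that the noise turns a given initial point into a uniformly distributed one. Steps 4 and 5 combine these facts to obtain the convergence of the height and the law of the labels.

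\para{Step 1: The estimate for oscillatory integrals.}
Call a smooth function $F$, possibly depending on $\eps$, \emph{admissible} if it is supported in $D'\cap\{d\ge\eta\}$ and
\[
\bar F=0,\qquad|F|+|v\cdot\nabla F|\lesssim1,\qquad|\mathbf n\cdot\nabla F|\lesssim1/d .
\]

\begin{lem}\label{osc}
Let $F$ be admissible. Let $z$ solve \eqref{ode} from a deterministic time $r$, with an $\mathscr F_r$-measurable initial point. There is a continuous martingale $M$ with $M_r=0$ and $d\langle M\rangle_t/dt\lesssim\eta^2$ such that, for $r\le t<\tau_*$,
\[
\Big|\eta\int_r^tF(z_u)\xi_u\,du-M_t\Big|\lesssim\eta+\eta^2\int_r^t\frac{du}{d(z_u)\vee\eta}.
\]
\end{lem}
\para{Proof:} Put $G_0=F$ and
\[
G_{j+1}(z)=\cT(z)\int_0^1(u-\tfrac12)\,G_j(\phi_{u\cT(z)}z)\,du .
\]
Then $v\cdot\nabla G_{j+1}=G_j$ and $\bar G_{j+1}=0$. By Lemma \ref{orbits}, $|G_j|\lesssim1$ and $|\nabla(G_j\circ\phi_s)|\lesssim(1+s)/d$ for $j\le2$.

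Let $\iota$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. If $\|f\|_*<\infty$, two integrations by parts show that the improper integral $\mathcal If(z)=\int_0^\infty F(\phi_sz)f(s)\,ds$ equals
\[
\int_0^2F(\phi_sz)\,\iota(s)f(s)\,ds+\int_1^\infty G_2(\phi_sz)\,\big((1-\iota)f\big)''(s)\,ds .
\]
Since $\int_1^\infty(1+s)s^{\alpha-3}ds<\infty$, we obtain
\begin{equation}\label{Ibound}
|\mathcal If|+d\,|\nabla\mathcal If|\lesssim\|f\|_* .
\end{equation}
The function $\mathcal If$ vanishes outside $D'\cap\{d\ge\eta\}$.

Define $K(z,u)=\mathcal I[k(u+\cdot)](z)$ and the corrector
\[
\chi(z,t)=\mathcal Im_t(z)=\int_{-\infty}^tK(z,t-u)\,dW_u .
\]
For fixed $\eps$, the $j$th derivatives of $G_i\circ\phi_s$ grow at most like $s^j$, as one sees in the coordinates $(S,\vartheta)$. Further integrations by parts thus show that $K$ and $\chi$ are smooth in $z$. We have $v\cdot\nabla K+\partial_uK=-F(z)k(u)$. Hence, for fixed $z$,
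\[
d\chi(z,t)=K(z,0)\,dW_t-\big(F(z)\xi_t+v\cdot\nabla\chi(z,t)\big)dt .
\]
Along an adapted $C^1$ path, the It\^o--Wentzell formula \cite[Theorem 3.3.1]{Kun} adds only the term $\dot z_t\cdot\nabla\chi\,dt$. Therefore
\[
d[\chi(z_t,t)]=K(z_t,0)\,dW_t-F(z_t)\xi_t\,dt+(\dot z_t-v(z_t))\cdot\nabla\chi(z_t,t)\,dt .
\]
Take $M_t=\eta\int_r^tK(z_u,0)\,dW_u$. Before $\tau_*$ we have $|\dot z-v|\lesssim\eta$ and $\|m_t\|_*\lesssim1$. The assertion now follows from \eqref{Ibound}. \qed

\begin{lem}\label{edge}
Let $J$ be a compact interval inside an edge, with $\Gamma^{-1}(J)\subset D$. Let $r\ge0$ and $\tau\ge1$ be deterministic, with $r+\tau\le T/\eps$. With probability tending to one, if $\Gamma(z_r)\in J$ then
\[
S(z_t)-S(z_r)-(Z_t-Z_r)=\tO(\eta\tau^{1/2})
\]
for all $t\in[r,r+\tau]$ up to the exit of $\Gamma(z)$ from $J$.
\end{lem}
\para{Proof:} Up to that exit and before $\tau_*$,
\[
\frac d{dt}\big(S(z_t)-Z_t\big)=\eta\xi_t\,(V\cdot\nabla S-1)(z_t)+\tO(\eta^2).
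\]
By \eqref{means}, $V\cdot\nabla S-1$ becomes admissible after multiplication by a fixed cut-off function on $\G$ which equals $1$ on $J$. Apply Lemma \ref{osc} and Doob's inequality, and note that $\eta^2\tau\le C\eta\tau^{1/2}$. \qed

\para{Step 2: Crossing the separatrices from most initial points.}
Fix $r\in[0,T/\eps]$, and let $z_t(x)$ solve \eqref{ode} with $z_r(x)=x$. Let $\zeta(x)$ be the minimum of $T/\eps$ and its exit time from $D$. The Jacobian of $x\mapsto z_t(x)$ with respect to $\mm$ is
\[
\mathcal J_t(x)=\det Dz_t(x)\,\varrho(z_t(x))/\varrho(x).
\]

\begin{lem}\label{liou}
As $\eps\to0$,
\[
\sup_{r\le t\le\zeta(x)}\Big(|S(z_t(x))-S(x)-(Z_t-Z_r)|+|\log\mathcal J_t(x)|\Big)\to0
\]
in measure with respect to $\mm|_D\otimes\PP$, uniformly in $r$.
\end{lem}
\para{Proof:} Let $\psi=1-\iota(d/\eta)$, which vanishes on $\{d\le\eta\}$ and equals $1$ on $\{d\ge2\eta\}$. Let $U$ be either $S$ or $\log\varrho$, and let primes denote derivatives with respect to $\cH$ along the edges. We have
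\[
I'=\pm\cT,\qquad\Theta'=\pm\int_0^{\cT}\dv V(\phi_s\,\cdot)\,ds .
\]
By Lemma \ref{orbits}, $|U'|\le C\cT$ on $D'$, and $|U''|\lesssim1/d$ where $d\ge\eta$.

Define $U_\eta$ on the tree $\G_0$ by $U_\eta(y_0)=U(y_0)$ and $U_\eta'=\psi U'$. Then $U_\eta\circ\Gamma$ is smooth and $|U-U_\eta|\lesssim\eta$. Put
\[
F_1=\psi\,(V\cdot\nabla S-1),\qquad F_2=\psi\,(\dv V+V\cdot\nabla\log\varrho).
\]
Both functions have zero orbit averages, by \eqref{means} and because $\varrho\Theta$ is constant on each edge. After multiplication by a fixed cut-off on $\G$ which equals $1$ on $\Gamma(D)$, they are admissible. Since $\dv v=0$, before $\zeta\wedge\tau_*$ we have
\begin{align*}
\frac d{dt}\big(S_\eta(z_t)-Z_t\big)&=\eta\xi_tF_1(z_t)-\eta\xi_t(1-\psi)(z_t)+\tO(\eta^2),\\
\frac d{dt}\big(\log\det Dz_t+(\log\varrho)_\eta(z_t)\big)&=\eta\xi_tF_2(z_t)+\eta\xi_t\big((1-\psi)\dv V\big)(z_t)+\tO(\eta^2).
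\end{align*}
Observe that $\eta(1-\psi)\le2\eta^2/(d\vee\eta)$.

Let $\zeta'(x)$ be the minimum of $\zeta(x)$, $\tau_*$ and the first time at which $|\log\mathcal J_t(x)|=1$. Let $Q(x)$ be the supremum in the statement, taken only over $r\le t\le\zeta'(x)$; put $Q=0$ if $\tau_*\le r$. By Lemma \ref{osc} and Doob's inequality,
\[
\E Q(x)\lesssim\eta+\eta\eps^{-1/2}+\eta^2\,\E\int_r^{T/\eps}\frac{\mathbf 1_{\{t<\zeta'(x)\}}}{d(z_t(x))\vee\eta}\,dt .
\]
For each realisation of the noise, $x\mapsto z_t(x)$ is a diffeomorphism. It maps $\{x\in D:t<\zeta'(x)\}$ into $D$, and $\mathcal J_t\ge e^{-1}$ on this set. A change of variables and Lemma \ref{orbits}(a) give
\[
\int_D\E Q\,d\mm\lesssim\eta\eps^{-1/2}+\eta^2\eps^{-1},
\]
which tends to zero, the logarithmic factors included. If $Q(x)<1$ and $\tau_*>T/\eps$, then $\zeta'(x)=\zeta(x)$. This proves the lemma. \qed

\para{Step 3: Randomisation by the noise.}
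Let $J'$ be a compact interval inside an edge, with $\Gamma^{-1}(J')\subset D$ and $d\cT/dS\ne0$ on $J'$. Let $J\subset J'$ be a compact interval at distance at least $2\kappa>0$ from the endpoints of $J'$. Fix $0\le t_0<t_1\le T$, and put
\[
\delta=t_1-t_0,\qquad\gamma(\delta)=\PP\Big(\sup_{[0,\delta]}|B|\ge\kappa\Big).
\]
Thus $\gamma(\delta)\to0$ as $\delta\to0$. Let $\sE$ be generated by $\xi$ outside the interval $(t_0/\eps,t_1/\eps)$. The path $z$ up to time $t_0/\eps$ is $\sE$-measurable, and so is the flow of \eqref{ode} after time $t_1/\eps$.

On the event $\{\Gamma(z_{t_0/\eps})\in J\}$, define
\[
\hat z=(\hat S,\hat\vartheta),\qquad\hat S=S(z_{t_0/\eps})+Z_{t_1/\eps}-Z_{t_0/\eps},
\]
where $\hat\vartheta$ is uniform on $\R/\mathbb Z$ and independent of everything else. We regard $\hat z$ as a point of $\Gamma^{-1}(J')$ if $\hat S\in S(J')$. Otherwise any function of $\hat z$ is set to zero. By Lemma \ref{CM},
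\begin{equation}\label{dens}
\text{given $\sE$, the variable $\hat S$ is Gaussian with variance at least $c\delta^{2H}$.}
\end{equation}

\begin{lem}\label{rand}
Let $\Phi$ range over the $\sE\otimes\mathscr B(\R^2)$-measurable functions with $|\Phi|\le1$ which vanish off the event $\{\Gamma(z_{t_0/\eps})\in J\}$. Then
\[
\limsup_{\eps\to0}\ \sup_\Phi\big|\E\Phi(z_{t_1/\eps})-\E\Phi(\hat z)\big|\le2\gamma(\delta).
\]
\end{lem}
\para{Proof:} Over $J'$, equation \eqref{ode} takes the form
\begin{equation}\label{cyl}
\dot S=\eta\xi\,a(S,\vartheta)+\eta^2\xi^2a_2,\qquad\dot\vartheta=\omega(S)+\eta\xi\,b(S,\vartheta)+\eta^2\xi^2b_2 .
\end{equation}
Here $\omega=1/\cT$, $\int_0^1a\,d\vartheta=1$, and $a_2,b_2$ are smooth functions of $(S,\vartheta,\eta\xi)$. Extend the coefficients to the cylinder $\R\times\R/\mathbb Z$ so that they are bounded with bounded derivatives when $|\eta\xi|\le1$. We can keep $\int_0^1a\,d\vartheta=1$, $\inf\omega>0$ and $\omega'\ne0$ everywhere. The proofs of Lemmas \ref{osc} and \ref{edge} apply on the whole cylinder, with $d\equiv1$.

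Start the extended system from $z_{t_0/\eps}$, or from a fixed point if $\Gamma(z_{t_0/\eps})\notin J$, and extend $\Phi$ by zero outside $\Gamma^{-1}(J')$. The two systems agree until they leave $J'$. By Lemma \ref{edge}, the upper limit of the probability of leaving is at most $\gamma(\delta)$. So it suffices to prove that the supremum tends to zero for the extended system, whose solution we still call $z$.

As $2H>1$, we can choose finitely many exponents
\[
1=\beta_1>\beta_2>\dots>\beta_n=\frac H{1+H}\qquad\text{with}\qquad H\beta_{j+1}>\frac{\beta_j}2 .
\]
Divide the time interval at points $t_0/\eps=r_0<r_1<\dots<r_n=t_1/\eps$. The lengths $\tau_j=r_j-r_{j-1}$ are given by
\[
\eta\tau_n^{1+H}=\ell,\qquad\tau_j=\eps^{-\beta_j}\quad(1<j<n),
\]
and $\tau_1\sim\delta/\eps$ is the remainder. Let $\sE_j\supset\sE$ be generated by $\xi$ outside $(r_{j-1},r_j)$. Put
\[
S^{(j)}=S(z_{r_j})+Z_{r_n}-Z_{r_j},
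\]
so that $S^{(0)}=\hat S$.

We first compare $S^{(j)}$ with $S^{(j-1)}$ for $1\le j<n$. Their difference is $\sE_{j+1}$-measurable. By Lemma \ref{edge}, it is $\tO(\eta\tau_j^{1/2})$ with probability tending to one. Given $\sE_{j+1}$, the variable $S^{(j-1)}$ is Gaussian with standard deviation at least $c\eta\tau_{j+1}^H$, by Lemma \ref{CM}. The ratio $\tau_j^{1/2}/\tau_{j+1}^H$ is at most a positive power of $\eps$. Hence the conditional laws of $S^{(j)}$ and $S^{(j-1)}$ are at a total variation distance which tends to zero in probability. Summing over $j$ gives
\begin{equation}\label{chain}
\sup_\Phi\big|\E\Phi(S^{(n-1)},\hat\vartheta)-\E\Phi(\hat z)\big|\to0 .
\end{equation}

It remains to treat the last interval. Shift it to $[0,\tau]$, where $\tau=\tau_n$. Write $(S_t,\vartheta_t)$ for the solution, with $\vartheta$ lifted to $\R$, and freeze the frequency and its derivative at $\omega_0=\omega(S_0)$ and $\omega_0'=\omega'(S_0)$. Consider the following bounds, for all $t\le\tau$ and $2\pi\inf\omega\le|\nu|\le1/\eps$:
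\begin{equation}\label{typ}
|\xi_t|\le C\ell,\qquad\Big|\int_0^t\xi_r\,dr\Big|\le C\ell\tau^H,\qquad\Big|\int_0^t\xi_re^{i\nu r}dr\Big|\le C\ell\tau^{1/2}.
\end{equation}
They hold with probability tending to one. Indeed, the first follows from Lemma \ref{noise}. The second integral has variance at most $C\tau^{2H}$. The third has variance at most $C\tau$, because the spectral density is integrable and is bounded away from the origin. A Gaussian union bound over a grid in $(t,\nu)$ of mesh $\eps^3$, together with the first bound, proves the other two. The functions $u_1,u_2$ of Lemma \ref{CM} also satisfy \eqref{typ}.

Define two $\R^2$-valued functionals of the forcing:
\[
\Xi=\Big(\frac{S_\tau-S_0}{\eta\tau^H},\ \frac{\vartheta_\tau-\vartheta_0-\omega_0\tau}{\omega_0'\ell}\Big),\qquad
\mathcal A=\Big(\frac1{\tau^H}\int_0^\tau\xi_r\,dr,\ \frac1{\tau^{1+H}}\int_0^\tau(\tau-r)\xi_r\,dr\Big).
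\]
The following claim is proved in Appendix B.

\para{Claim:} \emph{The difference $\Xi-\mathcal A$ and its derivatives in the directions $u_1,u_2$ tend to zero as $\eps\to0$. The convergence is uniform over continuous functions $\xi$ satisfying \eqref{typ} with a given $C$, and over $S_0$ in a bounded set.}

\medskip
Write $\xi=\xi^\perp+g_1u_1+g_2u_2$ as in Lemma \ref{CM}, and condition on $\xi^\perp$. This fixes $\sE_n$ and the point $(S_0,\vartheta_0)$. By the choice of the $u_i^0$, we have $\mathcal A=\mathcal A(\xi^\perp)+g$.

By Lemma \ref{edge}, the laws of $S_0$ are tight, and so are those of $g$. With probability tending to one, $\xi^\perp$ satisfies \eqref{typ} with a larger constant. The Claim then shows that $g\mapsto\Xi-\mathcal A(\xi^\perp)$ converges to the identity in $C^1$ on any fixed ball, in probability. A map which is $C^1$-close to the identity on a ball is injective there. By the change of variables formula, the conditional laws of $\Xi$ and $\mathcal A$ are therefore at a total variation distance which tends to zero in probability.

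We may thus replace $z_{r_n}$ by
\[
\big(S_0+\eta\tau^H\mathcal A_1,\ \ \vartheta_0+\omega_0\tau+\omega_0'\ell\mathcal A_2\ \ {\rm mod}\ 1\big).
\]
The first coordinate is exactly $S^{(n-1)}$. Given $\xi^\perp$ and $\mathcal A_1$, the variable $\mathcal A_2$ is Gaussian with variance bounded below. Moreover $|\omega_0'|\ell\to\infty$ in probability. Hence the conditional law of the second coordinate converges to the uniform law in total variation. Together with \eqref{chain}, this proves the lemma. \qed

\para{Step 4: The estimate for $S(\Gamma(X^\eps))-B$.}
\begin{lem}\label{height}
The assertions of Theorem \ref{thm1} on the existence of the solution and on the height hold. Moreover, the laws of $(B,\Gamma(X^\eps))$ are tight, and the second component of every limit point is a lift of the first.
\end{lem}
\para{Proof:} Let $\mathcal Q^\eps$ be the supremum of $|S(z_t)-Z_t|$ up to the minimum of $T/\eps$ and the exit time from $D$. We show that $\mathcal Q^\eps\to0$ in probability. Let $e$ be the interior of the edge containing $y_0$. On the event that $B$ stays in $S(e)$ during $[0,T]$, this follows from Lemma \ref{edge}.

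Otherwise $B$ reaches the height of a vertex at an end of $e$. By Lemma \ref{orbits}(b), this event is covered by countably many events of the form
\[
A=\{B([0,t_0])\subset S(e)\cap(-L,L),\ \ B_{t_0}\in\operatorname{int}S(J)\},
\]
with $t_0<T$ and $J\subset J'\subset e$ as in Step 3. We ignore here the paths for which $|B|$ reaches $L$ first, since Lemma \ref{edge} covers them too. It suffices to prove convergence on each $A$.

Take $t_1=t_0+\delta$. On $A$, Lemma \ref{edge} shows that $\Gamma(z_{t_0/\eps})\in J$ with probability tending to one. It also controls $S(z)-Z$ up to time $t_1/\eps$, outside an event whose probability has upper limit at most $\gamma(\delta)$.

For $\theta>0$, let $\Phi(x)$ be the indicator that $\Gamma(z_{t_0/\eps})\in J$, that $x\in D$, and that the supremum in Lemma \ref{liou}, with $r=t_1/\eps$, exceeds $\theta$. By \eqref{dens}, the conditional density of $\hat z$ with respect to $\mm$ is at most $C\delta^{-H}$. Hence $\E\Phi(\hat z)\to0$ by Lemma \ref{liou}. Lemma \ref{rand} now gives
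\[
\limsup_{\eps\to0}\PP(A\cap\{\mathcal Q^\eps>2\theta\})\le3\gamma(\delta).
\]
Letting $\delta\to0$ proves that $\mathcal Q^\eps\to0$.

Consequently, on $\{\sup_{[0,T]}|B|<L-1\}$ the solution stays in $D$ with probability tending to one, and then the cut-off has no effect. Letting $L\to\infty$ gives the first two assertions.

Finally, if the height of a continuous path in $\G_0$ oscillates by $\theta<\rho$ on a time interval, then the path has diameter at most $2\theta$ there. The sets $\{|S|\le L\}$ are compact. Tightness and the last assertion follow. \qed

\para{Step 5: The identification of the limit.}
Let $(B,Y)$ be a limit point, and let $\eps\to0$ along the corresponding sequence. By Lemma \ref{char}, it remains to prove \eqref{onestep}. Fix $O$, $t_0$ and $t$. By symmetry we may assume that the branches lie above $S(O)$.

Let $\Lambda$ be a Lipschitz function of $(B,Y|_{[0,t_0]})$ with $|\Lambda|\le1$. Assume that, for some $\kappa>0$ and $L$, it vanishes unless
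\begin{equation}\label{margin}
\begin{gathered}
Y_{t_0}\in e_0,\qquad|S(Y_{t_0})-B_{t_0}|<\kappa,\qquad B_{t_0}<S(O)-4\kappa,\qquad B_t>S(O)+4\kappa,\\
\sup_{[t_0,t]}|B-S(O)|<\rho-4\kappa,\qquad\sup_{[0,T]}|B|<L-1 .
\end{gathered}
\end{equation}
These conditions define open sets which almost surely exhaust $A(O,t_0,t)$. So it suffices to show that $\E[\Lambda\,(\mathbf 1_{\{Y_t\in e_1\}}-p_1)]=0$. On \eqref{margin}, the point $Y_t$ is not a vertex. With $Y^\eps_u=\Gamma(z_{u/\eps})$, this expectation is therefore the limit of
\[
\mathcal E^\eps=\E\big[\Lambda(B,Y^\eps|_{[0,t_0]})\,(\mathbf 1_{\{Y^\eps_t\in e_1\}}-p_1)\big].
\]

Take $t_1=t_0+\delta<t$, and use Step 3 with
\[
J=\{y\in e_0:3\kappa\le S(O)-S(y)\le\rho-3\kappa\},\qquad
J'=\{y\in e_0:\kappa\le S(O)-S(y)\le\rho-\kappa\}.
\]
Let $\tilde Z$ be the path which is constant on $[t_0,t_1]$, starts at $0$, and elsewhere has the increments of $u\mapsto Z_{u/\eps}$. Then $\Lambda^\eps=\Lambda(\tilde Z,Y^\eps|_{[0,t_0]})$ is $\sE$-measurable, and it vanishes unless $Y^\eps_{t_0}\in J$. By \eqref{Z}, replacing $\Lambda$ by $\Lambda^\eps$ changes $\mathcal E^\eps$ by at most $C\,\E\sup_{[0,\delta]}|B|+o(1)$.

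Let $\varphi$ be the flow of \eqref{ode} from time $t_1/\eps$ to time $t/\eps$, and put
\[
\Phi(x)=\Lambda^\eps\,\big(\mathbf 1_{\{\Gamma(\varphi(x))\in e_1\}}-p_1\big).
\]
Let $\Delta_0$ be the interval of radius $\kappa$ around $S(Y^\eps_{t_0})$. We have $\limsup\PP(\hat S\notin\Delta_0)\le\gamma(\delta)$. By Lemma \ref{rand},
\begin{equation}\label{reduce}
\limsup_{\eps\to0}|\mathcal E^\eps|\le\limsup_{\eps\to0}\big|\E[\Phi(\hat z)\mathbf 1_{\{\hat S\in\Delta_0\}}]\big|+3\gamma(\delta)+C\,\E\sup_{[0,\delta]}|B| .
\end{equation}

We evaluate the first term on the right by comparing areas. By Lemma \ref{liou} and Markov's inequality, there are numbers $\theta_\eps\to0$ with the following property. With probability tending to one, the supremum in that lemma, with $r=t_1/\eps$, is at most $\theta_\eps$ outside a subset of $D$ of $\mm$-measure at most $\theta_\eps$. Call the remaining points \emph{good}. Work on this $\sE$-measurable event, and suppose that $\Lambda^\eps\ne0$.

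For an interval $\Delta\subset\Delta_0$, let $R_\Delta$ be the annulus over $e_0$ with heights in $\Delta$. Then $\mm(R_\Delta)=w_{e_0}|\Delta|$. For $u\in[t_1,t]$, the height at time $u/\eps$ of a good point of $R_\Delta$ is within $2\kappa+\theta_\eps$ of $\tilde Z_u$. By \eqref{margin}, such a point stays within distance $\rho$ of $O$ and ends on one of the two branches.

The good points of $R_\Delta$ which end on $e_i$ are mapped injectively, with Jacobian at least $e^{-\theta_\eps}$, into an annulus over $e_i$. The heights in this annulus fill an interval of length $|\Delta|+2\theta_\eps$. Hence
\[
\mm\{x\in R_\Delta:\Gamma(\varphi(x))\in e_i\}\le e^{\theta_\eps}w_{e_i}(|\Delta|+2\theta_\eps)+\theta_\eps,\qquad i=1,2 .
\]
The two left-hand sides add up to at least $w_{e_0}|\Delta|-\theta_\eps$, and $w_{e_0}=w_{e_1}+w_{e_2}$. So both inequalities are asymptotically equalities:
\[
\sup_{\Delta\subset\Delta_0}\big|\mm\{x\in R_\Delta:\Gamma(\varphi(x))\in e_1\}-p_1\mm(R_\Delta)\big|\le C\theta_\eps .
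\]

By \eqref{dens}, the conditional law of $\hat z$ given $\sE$ is $q(S)\,dS\,d\vartheta$, where the supremum and the total variation of $q$ are at most $C\delta^{-H}$. Integrating by parts in $S$, we find that the conditional expectation of $\Phi(\hat z)\mathbf 1_{\{\hat S\in\Delta_0\}}$ is at most $C\delta^{-H}\theta_\eps$ in absolute value. The first term on the right of \eqref{reduce} is therefore zero. Letting $\delta\to0$ gives $\mathcal E^\eps\to0$, which proves \eqref{onestep}.

All limit points thus have the law in Definition \ref{def}, and Theorem \ref{thm1} follows. \qed

\section*{Appendix A: Periodic Orbits near a Separatrix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
We prove Lemma \ref{orbits}. Near a saddle $O$, the Morse lemma gives coordinates in which $\cH-\cH(O)=pq$. In these coordinates the flow is
\[
\dot p=\lambda(p,q)\,p,\qquad\dot q=-\lambda(p,q)\,q,
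\]
with $\lambda$ smooth and nowhere zero. In particular $|\nabla\cH|^2\ge c|pq|$ near $O$. Away from the saddles, $|\nabla\cH|$ is bounded below on $D'$.

The separatrix consists of $O$ and two homoclinic orbits. A nearby orbit with $|pq|=h$ crosses a fixed small square $[-r,r]^2$ once or twice in each period. The time it spends outside the square is a smooth function of $h$, up to $h=0$. Each crossing consists of two halves. Up to exchanging $p$ and $q$, the duration of a half is
\[
\int_{\sqrt h}^r\frac{dp}{p\,|\lambda(\pm p,\pm h/p)|}.
\]
This is of order $|\log h|$, and its derivative in $h$ is $-1/(2|\lambda(0,0)|h)+O(h^{-1/2})$. This proves (b) and the bounds on $\cT$. Since $|dI|=\cT|d\cH|$, we also get
\[
\int_{D'}(d\vee\eta)^{-1}dx\le C\int_0^1\frac{1+|\log h|}{h\vee\eta}\,dh+C\lesssim1,
\]
which completes (a).

For (c), let $\mathbf e$ be a unit vector. Since $\cH\circ\phi_s=\cH$, we can write
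\begin{equation}\label{frame}
D\phi_s(z)\mathbf e=c_s\,v(\phi_sz)+(\nabla\cH(z)\cdot\mathbf e)\,\mathbf n(\phi_sz),\qquad|c_0|\le|v(z)|^{-1}\le Cd^{-1/2}.
\end{equation}
The variational equation gives
\[
\dot c_s\,v=(\nabla\cH(z)\cdot\mathbf e)\,(Dv\,\mathbf n-D\mathbf n\,v),
\]
with the vector fields evaluated at $\phi_sz$. Now $|Dv\,\mathbf n-D\mathbf n\,v|\le C/|\nabla\cH|$ and $|v|=|\nabla\cH|$. By (a), it follows that $|\dot c_s|\le C/d$, so $|c_s|\le C(1+s)/d$. The bound on $\nabla(F\circ\phi_s)$ follows from \eqref{frame}. Differentiating $\phi_{\cT(z)}z=z$ gives $\nabla\cT(z)\cdot\mathbf e=c_0-c_{\cT}$, and hence $|\nabla\cT|\le C\cT/d\lesssim1/d$. \qed

\section*{Appendix B: The Proof of Claim in Lemma \ref{rand}}
\setcounter{equation}{0}
\renewcommand{\theequation}{B.\arabic{equation}}
Recall that $\eta\tau^{1+H}=\ell$. Thus $\eta\tau^H\lesssim\tau^{-1}$ and $\eta\tau\lesssim\tau^{-H}$, and any negative power of $\tau$ absorbs all powers of $\ell$. Since $S_0$ is bounded, $|\omega_0'|$ is bounded below.

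Consider first the times up to which $|S_t-S_0|\le\ell^2\eta\tau^H$. Write $\vartheta_t=\vartheta_0+\omega_0t+\psi_t$. By \eqref{cyl}, $|\dot\psi|+|\dot S|\lesssim1/\tau$. Let $F(S,\vartheta)$ be smooth, with bounded derivatives and zero mean in $\vartheta$. Let $f$ be one of $\xi,u_1,u_2$, and let $G$ be a $C^1$ function of time. We claim that
\begin{equation}\label{abel}
\Big|\int_0^tf_r\,F(S_r,\vartheta_r)\,G_r\,dr\Big|\lesssim\tau^{1/2}\big(\sup|G|+\tau\sup|\dot G|\big).
\end{equation}
To see this, expand $F$ in a Fourier series in $\vartheta$. The $j$th term, $j\ne0$, is $f_re^{2\pi ij\omega_0r}$ multiplied by
\[
\hat F_j(S_r)\,e^{2\pi ij(\vartheta_0+\psi_r)}\,G_r .
\]
The supremum and the total variation of this factor are $\lesssim j^{-4}(\sup|G|+\tau\sup|\dot G|)$. For $2\pi|j|\omega_0\le1/\eps$, integrate by parts and use the third bound in \eqref{typ}. The other modes contribute $\tO(\tau\eps^3\sup|G|)$. This proves \eqref{abel}.

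Taking $F=a-1$ and $G=1$ gives
\begin{equation}\label{Sexp}
S_t-S_0=\eta\int_0^t\xi_r\,dr+\tO(\eta\tau^{1/2}).
\end{equation}
By \eqref{typ}, the right-hand side is at most $C\ell\eta\tau^H$ in absolute value. So the restriction on $|S_t-S_0|$ is never attained when $\eps$ is small, and \eqref{abel} and \eqref{Sexp} hold on all of $[0,\tau]$. Next,
\begin{align*}
\vartheta_\tau-\vartheta_0-\omega_0\tau&=\omega_0'\int_0^\tau(S_t-S_0)\,dt+\tO(\eta^2\tau^{1+2H}+\eta\tau)\\
&=\omega_0'\,\eta\int_0^\tau(\tau-r)\xi_r\,dr+\tO(\tau^{1/2-H}).
\end{align*}
Together with \eqref{Sexp}, this shows that $\Xi-\mathcal A=\tO(\tau^{1/2-H})$.

Now let $(P,Q)$ be the derivative of $(S,\vartheta)$ in the direction $u=u_i$. Then $P_0=Q_0=0$ and $|u|\le C\tau^{H-1}$. Differentiating \eqref{cyl} gives
\begin{align*}
\dot P&=\eta u\,a+\eta\xi\,(\partial_\vartheta a)\,Q+\tO\big(\eta|P|+\eta^2|Q|+\eta^2|u|\big),\\
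\dot Q&=\omega'(S)P+\tO\big(\eta|u|+\eta|P|+\eta|Q|\big).
\end{align*}
Put $\mathcal N=\sup_{[0,\tau]}\big(|P|/(\eta\tau^H)+|Q|/\ell\big)$, which is finite. The second equation gives $\sup|Q|+\tau\sup|\dot Q|\lesssim1+\mathcal N$. Apply \eqref{abel} to $u\,(a-1)$ and to $\xi\,(\partial_\vartheta a)\,Q$. The first equation then yields
\[
\frac{P_t}{\eta\tau^H}=\frac1{\tau^H}\int_0^tu_r\,dr+\tO\big(\tau^{1/2-H}(1+\mathcal N)\big).
\]
Substituting this into the second equation, and using $\omega'(S_t)-\omega_0'=\tO(1/\tau)$, we obtain
\[
\frac{Q_t}{\ell}=\frac{\omega_0'}{\tau^{1+H}}\int_0^t(t-r)u_r\,dr+\tO\big(\tau^{1/2-H}(1+\mathcal N)\big).
\]
The leading terms are bounded. Hence $\mathcal N\le C+o(1)(1+\mathcal N)$, so $\mathcal N\le C$ for small $\eps$. At $t=\tau$, the last two formulas say that the derivative of $\Xi-\mathcal A$ in the direction $u$ is $\tO(\tau^{1/2-H})$. This proves the Claim. \qed

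\begin{thebibliography}{99}
\bibitem{An} D. V. Anosov, Averaging in systems of ordinary differential equations with rapidly oscillating solutions, Izv. Akad. Nauk SSSR Ser. Mat. 24 (1960), 721--742.
\bibitem{BF} M. Brin and M. Freidlin, On stochastic behavior of perturbed Hamiltonian systems, Ergodic Theory Dynam. Systems 20 (2000), 55--76.
\bibitem{DLS} Yu. A. Davydov, M. A. Lifshits and N. V. Smorodina, Local Properties of Distributions of Stochastic Functionals, Amer. Math. Soc., 1998.
\bibitem{D} H. Doss, Liens entre \'equations diff\'erentielles stochastiques et ordinaires, Ann. Inst. H. Poincar\'e Sect. B 13 (1977), 99--125.
\bibitem{FW} M. I. Freidlin and A. D. Wentzell, Random perturbations of Hamiltonian systems, Mem. Amer. Math. Soc. 109 (1994), no. 523.
\bibitem{GILN} C. Gomez, G. Iyer, H. Le and A. Novikov, An oscillator driven by algebraically decorrelating noise, arXiv:2107.07363.
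\bibitem{HL1} M. Hairer and X.-M. Li, Averaging dynamics driven by fractional Brownian motion, Ann. Probab. 48 (2020), 1826--1860.
\bibitem{HL2} M. Hairer and X.-M. Li, Generating diffusions with fractional Brownian motion, Comm. Math. Phys. 396 (2022), 91--141.
\bibitem{Kh} R. Z. Khasminskii, On the principle of averaging the It\^o's stochastic differential equations, Kybernetika 4 (1968), 260--279.
\bibitem{Kun} H. Kunita, Stochastic Flows and Stochastic Differential Equations, Cambridge Univ. Press, 1990.
\bibitem{Ku} H. J. Kushner, Approximation and Weak Convergence Methods for Random Processes, MIT Press, 1984.
\bibitem{LPSY} X.-M. Li, C. Piernot, S. Sobczak and K. Ying, Fluctuations from a random fractional averaging limit, arXiv:2512.08621.
\bibitem{MVN} B. B. Mandelbrot and J. W. Van Ness, Fractional Brownian motions, fractional noises and applications, SIAM Rev. 10 (1968), 422--437.
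\bibitem{N} A. Neishtadt, Averaging method for systems with separatrix crossing, Nonlinearity 30 (2017), 2871--2917.
\bibitem{NR} D. Nualart and A. R\u{a}\c{s}canu, Differential equations driven by fractional Brownian motion, Collect. Math. 53 (2002), 55--81.
\bibitem{PIX} B. Pei, Y. Inahama and Y. Xu, Averaging principles for mixed fast-slow systems driven by fractional Brownian motion, arXiv:2001.06945.
\bibitem{Su} H. J. Sussmann, On the gap between deterministic and stochastic ordinary differential equations, Ann. Probab. 6 (1978), 19--41.
\bibitem{W} J. B. Walsh, A diffusion with a discontinuous local time, Ast\'erisque 52--53 (1978), 37--45.
\bibitem{Yan} S. Yan, Fast-oscillating random perturbations of Hamiltonian systems, arXiv:2307.14597.
\bibitem{YX} X. Yang and Y. Xu, Central limit theorem for slow-fast system under mixed fractional Brownian motion, arXiv:2604.25336.
\bibitem{Z} M. Z\"ahle, Integration with respect to fractal functions and stochastic calculus. I, Probab. Theory Related Fields 111 (1998), 333--374.
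\end{thebibliography}
\end{document}
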